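\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,fullpage}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\KRV}{KRV}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\krv}{\mathfrak{krv}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}

\title{The Kashiwara--Vergne Problem and Middle Convolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of Lie series turning the residues of a Fuchsian system into monodromy matrices is a formal Riemann--Hilbert map that respects tensor products. We prove that such a map commutes with Katz's convolution if and only if, up to conjugation, it solves the Kashiwara--Vergne problem. The moment map condition, the Poisson property and the Jacobian equation thus all follow from one property of the map. Combining convolution with twists of rank one, we bound the degree of divergence free Hamiltonians in Kontsevich's Lie world. As an application, the top weight rational cohomology of $\M_{g,n}$ vanishes in the virtual cohomological dimension as soon as $g\geq\max\big(2,\binom{n-1}{2}\big)$.
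\end{abstract}

\maketitle

\section{Introduction}

Naef \cite{N} showed that a Poisson bracket in Kontsevich's Lie world \cite{K} is determined within its gauge class by its moment map. Hence every tangential automorphism $F$ of the free Lie algebra with
\begin{equation}\label{eq:KV1}
F\big(\log(e^{x_1}\cdots e^{x_n})\big)=x_1+\dots+x_n
\end{equation}
linearizes the moduli space of flat connections on a punctured sphere, and recovers the symplectomorphism of Jeffrey \cite{Jef}. There are very many such $F$. Those coming from the Riemann--Hilbert map or from a Drinfeld associator also satisfy an equation for their Jacobian, and the two equations form the Kashiwara--Vergne (KV) problem \cite{AT,AET}. We ask what the KV problem says about the flat connections themselves.

Take any automorphism $F$ that is the identity on the abelianization. It sends a Fuchsian system with residues $x_i$ to the local system with monodromies $F(e^{x_i})$, and this respects tensor products. Besides the tensor product there is a second basic operation on both sides, the convolution with the kernel $(s-t)^\lambda$. Together with twists of rank one it drives Katz's algorithm \cite{Katz}. We use the convolution of Dettweiler and Reiter \cite{DR1,DR2}. Middle convolution is a quotient of it, and the two agree on generic systems.

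\begin{ThmA}
The map defined by $F$ commutes with convolution if and only if $F$ is a solution of the KV problem followed by an inner automorphism.
\end{ThmA}

The precise statement is Theorem \ref{thm:main}. It is not assumed that $F$ is tangential or that it satisfies \eqref{eq:KV1}. The proof rests on one identity, which says that the divergence is the infinitesimal generator of convolution on Hamiltonians. Commuting this generator with a twist produces infinitely many further equations, and these have a consequence for the moduli space of curves.

\begin{ThmB}
Let $g,n\geq2$ and $g\geq\binom{n-1}{2}$. Then $\mathrm{Gr}^W_{6g-6+2n}H^{4g-4+n}(\M_{g,n};\mathbb Q)=0$.
\end{ThmB}

Here $4g-4+n$ is the virtual cohomological dimension \cite{Har}, and $6g-6+2n$ is the top weight. For $n\leq1$ the whole cohomology vanishes in the virtual cohomological dimension \cite{CFP,MSS}. We know of no earlier vanishing theorem in this degree for general $n$. The group in Theorem B is non-zero for $(g,n)=(2,4)$ \cite{Ch}, so the bound is sharp for $n=4$.

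The KV problem has known topological descriptions, by welded foams \cite{BND} and by the formality of the Goldman--Turaev Lie bialgebra \cite{AKKN1,AKKN2}. Closest to Theorem A is the work of Kuno \cite{Ku}, who describes the symmetric KV Lie algebra for $n=2$ by a truncated pentagon equation for two moving strands. That the actual Riemann--Hilbert map commutes with convolution is proved in \cite{DR2}, and Lemma \ref{lem:base} is the version of this fact for associators. What is new is that the property holds for every KV solution and for nothing else. The idea of deducing tangentiality from the invariance of a conjugacy class of matrix representations occurs in the work of Enriquez and Furusho on double shuffle relations \cite{EF}; see also \cite{Sch}. The graph complex argument for Theorem B uses tools from \cite{LV,SW}.

We do not settle the conjecture of Alekseev and Torossian \cite{AT} that for $n=2$ all KV solutions come from associators, up to the obvious one-parameter family. It is checked up to weight $29$ in \cite{NW}, and it does not follow from the recent proof of the Deligne--Drinfeld conjecture \cite{OAI,W}. Theorem B says nothing about weights below the top one.

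\section{Convolution in the Lie world}

Let $\kk$ be a field of characteristic zero and let $n\geq2$. We write $L_n$ for the completed free Lie algebra on $x_1,\dots,x_n$ and $A=\kk\langle\langle x_1,\dots,x_n\rangle\rangle$ for its completed enveloping algebra. We put
\[
z=x_1+\dots+x_n,\qquad R=A[[\lambda]],
\]
where $\lambda$ is central of degree $1$. All maps are continuous. Derivations and automorphisms of $A$ act on $R$ fixing $\lambda$, and on matrices entry by entry. Let $\Aut_+(L_n)$ be the group of automorphisms that induce the identity on the abelianization.

\subsection{Hamiltonians and divergence}

Let $|A|$ be the completed space of cyclic words, and let $|a|$ be the class of $a\in A$. For a word $w=x_{i_1}\cdots x_{i_m}$, with subscripts read modulo $m$, put
\[
\partial_l|w|=\sum_{r:\ i_r=l}x_{i_{r+1}}\cdots x_{i_{r+m-1}},\qquad
\Delta|w|=\sum_{r:\ i_{r-1}=i_r}|x_{i_{r+1}}\cdots x_{i_{r+m-1}}|.
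\]
Both operators vanish on $|1|$. Thus $\Delta$ deletes a repeated letter in all possible ways. If $H\in|A|$ is homogeneous of degree $m\geq1$, then the sum of all its rotations is
\begin{equation}\label{eq:h}
h=\sum_i x_i\,\partial_iH=\sum_i\partial_iH\,x_i,\qquad\text{and}\qquad |h|=mH .
\end{equation}
The Hamiltonian derivation of $H$ for the Kirillov--Kostant--Souriau bracket is $u_H(x_i)=[x_i,\partial_iH]$. By \eqref{eq:h} it kills $z$.

A derivation $u$ of $L_n$ is \emph{tangential} if $u(x_i)=[x_i,a_i]$ with $a_i\in L_n$. We always choose $a_i$ without linear term in $x_i$. Writing $a_i=\sum_ja_{ij}x_j$, the divergence of $u$ is $\dv u=\sum_i|x_ia_{ii}|$. A tangential derivation is \emph{special} if $u(z)=0$. Suppose that $u$ is special and homogeneous of degree $d$. Then $h=\sum x_ia_i=\sum a_ix_i$ is invariant under rotation, so $H=|h|/(d+1)$ satisfies
\begin{equation}\label{eq:div}
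\partial_iH=a_i,\qquad u=u_H,\qquad \dv u=\Delta H .
\end{equation}
The Hamiltonians obtained in this way are the functions of the Lie world, that is, trees modulo the Jacobi identity \cite{Dr,K,N}.

We recall the KV problem from \cite{AT,AET,AKKN1}. Tangential automorphisms are the exponentials of tangential derivations. Their Jacobian is the group cocycle $j$ with $j(e^u)=\frac{e^u-1}{u}\dv u$. A \emph{solution of the KV problem} is a tangential automorphism $F$ that satisfies \eqref{eq:KV1} and
\begin{equation}\label{eq:KV2}
j(F)=|f(z)|-\sum_i|f(x_i)|\qquad\text{for some }f\in s^2\kk[[s]].
\end{equation}
The graded Lie algebra $\krv_n$ consists of the special derivations whose divergence has the form of the right hand side of \eqref{eq:KV2}. The group $\KRV_n=\exp\krv_n$ acts simply transitively on the solutions by composition on the left.

Call an element of $|A|$ \emph{local} if it is a linear combination of the $|x_i^m|$ and $|z^m|$, $m\geq0$.

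\begin{Lem}\label{lem:local}
The operator $\Delta$ preserves local elements. A homogeneous special derivation $u_H$ of $L_n$ lies in $\krv_n$ if and only if $\Delta H$ is local.
\end{Lem}
\begin{proof}
For $m\geq2$ we have $\Delta|x_i^m|=m|x_i^{m-1}|$ and $\Delta|z^m|=m|z^{m-1}|$, and for $m=1$ we get constants. Let $u_H$ have degree $d$. The word $x_i^d$ does not occur in $a_i$, so $|x_i^{d+1}|$ does not occur in $H$ and $|x_i^d|$ does not occur in $\Delta H$. If $d=1$ this gives $\Delta H=0$. If $d\geq2$ and $\Delta H=\alpha|z^d|+\sum\alpha_i|x_i^d|$, it gives $\alpha_i=-\alpha$ for all $i$.
\end{proof}

\subsection{Additive convolution}

Let $E_1,\dots,E_n\in\Mat_n(R)$ be the diagonal matrix units. Let $X$ be the matrix all of whose rows equal $x=(x_1,\dots,x_n)$, and put $Y=X+\lambda$. So $Y_{jl}=x_l+\delta_{jl}\lambda$.

\begin{Def}[\cite{DR1,DR2}]
The \emph{additive convolution} is the algebra homomorphism
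\[
c\colon A\longrightarrow\Mat_n(R),\qquad c(x_i)=E_iY .
\]
\end{Def}

If $w$ has no constant term, then $c(w)=\sigma(w)Y$, where $\sigma$ is the linear map
\[
\sigma(x_{i_1}\cdots x_{i_m})=E_{i_1}YE_{i_2}\cdots YE_{i_m}.
\]
This matrix has the single non-zero entry $Y_{i_1i_2}\cdots Y_{i_{m-1}i_m}$, in position $(i_1,i_m)$. For $H\in|A|$ we write
\[
H^\lambda=e^{\lambda\Delta}H .
\]

\begin{Lem}\label{lem:basic}
\begin{itemize}
\item[i)] If $\rho\in R^n$ is a row vector with $\rho Y=0$, then $\rho=0$.
\item[ii)] If $w=\sum_{j,l}x_jw_{jl}x_l$, then $\sigma(w)_{jl}\equiv w_{jl}x_l$ modulo $\lambda$.
\item[iii)] If $H$ and $h$ are as in \eqref{eq:h}, then $\partial_lH^\lambda=\sum_j\sigma(h)_{lj}$.
\end{itemize}
\end{Lem}
\begin{proof}
i) We have $\rho Y=(\sum\rho_j)x+\lambda\rho$. The sum of its entries is $(\sum\rho_j)(z+\lambda)$. Hence $\sum\rho_j=0$, and then $\lambda\rho=0$.

ii) This is clear from the formula for $\sigma$.

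iii) Define $T|x_{i_1}\cdots x_{i_m}|=|Y_{i_mi_1}Y_{i_1i_2}\cdots Y_{i_{m-1}i_m}|$ and $T|1|=|1|$. At $\lambda=0$ this is the identity. Differentiating in $\lambda$ removes a factor $Y_{i_{r-1}i_r}$ with $i_{r-1}=i_r$, and the remaining factors are those attached to the shortened word. So $\frac{d}{d\lambda}T=T\Delta$ and $T=e^{\lambda\Delta}$. Now $\partial_l$ removes a factor $Y_{i_{r-1}i_r}$ with $i_r=l$. What is left is the entry of $\sigma$ on the rotation starting at $x_{i_r}$.
\end{proof}

The following identity is the heart of the paper. It says that convolution carries the Hamiltonian flow of $H^\lambda$ to that of $H$, up to a change of basis.

\begin{Prop}\label{prop:key}
For every homogeneous $H\in|A|$ of degree $d+1\geq2$ there is a matrix $W\in\Mat_n(R)$ of degree $d$ such that
\[
c\circ u_H=(u_{H^\lambda}+\ad_W)\circ c .
\]
\end{Prop}
\begin{proof}
It suffices to compare both sides on the $x_i$. Let $a_i=\partial_iH$ and $B=\sigma(h)$. The two expressions for $h$ in \eqref{eq:h} give
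\begin{equation}\label{eq:B}
BE_i=c(a_i)E_i,\qquad E_iBY=E_ic(h)=E_iYc(a_i).
\end{equation}
Therefore
\begin{equation}\label{eq:cu}
c(u_Hx_i)=E_iYc(a_i)-c(a_i)E_iY=E_iBY-BE_iY=E_i[B,Y]-[B,E_iY].
\end{equation}
By \eqref{eq:B} we also have $E_iBYE_i=E_iYBE_i$. So $[B,Y]=[B,X]$ vanishes on the diagonal.

Let $p_j=\sum_lB_{jl}$, which equals $\partial_jH^\lambda$ by Lemma \ref{lem:basic}. Then $(BX)_{jl}=p_jx_l$. The entry $(XB)_{jl}$ does not depend on $j$, so it equals $(XB)_{ll}=(BX)_{ll}=p_lx_l$. With $D=\mathrm{diag}(p_1,\dots,p_n)$ we obtain
\[
[B,Y]_{jl}=p_jx_l-p_lx_l=[x_l,p_l]+(p_jx_l-x_lp_l),\qquad\text{that is}\qquad [B,Y]=u_{H^\lambda}(Y)+[D,Y].
\]
Since $D$ commutes with $E_i$, substituting this into \eqref{eq:cu} proves the claim with $W=D-B$.
\end{proof}

\begin{Exa}
For $H=|x_ix_j|$ with $i\neq j$ we have $H^\lambda=H$. These are the Hamiltonians of the Schlesinger equations, whose invariance under convolution is known from Harnad duality \cite{Hd} and from \cite{HF}. For $H=|xyxy|-|xxyy|$ in two variables we get $\Delta H=-\frac13\big(|z^3|-|x^3|-|y^3|\big)$. So $H^\lambda\neq H$, but the difference is local.
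\end{Exa}

\begin{Rem}[Ass]
Proposition \ref{prop:key} is a statement about the associative world, since $H$ is an arbitrary cyclic word. The Lie condition enters only through the next lemma and Lemma \ref{lem:local}.
\end{Rem}

\subsection{Symmetries of the convolution}

We need the following fact, a form of which is used in \cite{Sch}.

\begin{Lem}\label{lem:lie}
Let $y$ be one of $x_1,\dots,x_n,z$, and let $w\in L_n$ be homogeneous of degree at least $2$. If $w\in yA+Ay$, then $w\in[y,L_n]$.
\end{Lem}
\begin{proof}
Complete $y$ to a system of free generators of degree one, and let $I$ be the Lie ideal generated by the other generators. Then $w\in I$. We have $A/Ay\cong U(I)$, and left multiplication by $y$ becomes $\ad_y$. So $w\in[y,U(I)]$. The Poincar\'e--Birkhoff--Witt projection $U(I)\to I$ commutes with the derivation $\ad_y$, whence $w\in[y,I]$.
\end{proof}

\begin{Prop}\label{prop:der}
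Let $u$ be a derivation of $L_n$, homogeneous of degree $d\geq1$. There is a matrix $U\in\Mat_n(R)$ of degree $d$ with
\begin{equation}\label{eq:inf}
c\circ u=(u+\ad_U)\circ c
\end{equation}
if and only if $u$ is the sum of an inner derivation and an element of $\krv_n$.
\end{Prop}
\begin{proof}
The inner derivation $\ad_b$ satisfies \eqref{eq:inf} with $U=c(b)-b\cdot1$. Let $u_H\in\krv_n$. By Lemma \ref{lem:local}, $H^\lambda-H$ is local with coefficients in $\kk[\lambda]$. The Hamiltonian derivation of $|x_i^m|$ is zero and that of $|z^m|$ is $-m\ad_{z^{m-1}}$. So $u_{H^\lambda}-u_H$ is an inner derivation of $R$, and \eqref{eq:inf} follows from Proposition \ref{prop:key}.

Conversely, assume \eqref{eq:inf}. On generators it reads
\begin{equation}\label{eq:gen}
\sigma(ux_i)\,Y=E_i\,u(X)+UE_iY-E_iYU .
\end{equation}

\emph{The derivation is tangential.} Write $ux_i=\sum x_jw_{jl}x_l$. Multiply \eqref{eq:gen} on the left by $E_j$ with $j\neq i$, and cancel $Y$ by Lemma \ref{lem:basic}. This gives $E_j\sigma(ux_i)=E_jUE_i$. Hence $w_{jl}=0$ whenever $j\neq i$ and $l\neq i$. So $ux_i\in x_iA+Ax_i$, and Lemma \ref{lem:lie} applies.

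\emph{It is special up to an inner derivation.} Now write $w=u(z)=\sum x_jw_{jl}x_l$. Summing \eqref{eq:gen} over $i$ gives $\sigma(w)Y=u(X)+[U,X]$. Let $\rho=e_j-e_1$ be the difference of two standard row vectors. Then $\rho X=\rho\,u(X)=0$, so
\[
\lambda\,\rho\,\sigma(w)=\rho\,(U-\sigma(w))X=r\,x\qquad\text{for some }r\in R.
\]
Reducing modulo $\lambda$ shows that $r$ is divisible by $\lambda$. We divide by $\lambda$ and reduce modulo $\lambda$ again. By Lemma \ref{lem:basic} we find that $w_{jl}-w_{1l}$ is independent of $l$. Call it $q_j$. Then
\[
w=\Big(\sum_jx_jq_j\Big)z+z\Big(\sum_lw_{1l}x_l\Big),
\]
and Lemma \ref{lem:lie} gives $u(z)\in[z,L_n]$. After subtracting an inner derivation we may therefore assume that $u=u_H$ is special.

\emph{Its divergence is local.} Let $\delta=u_{H^\lambda}-u_H$. Comparing \eqref{eq:inf} with Proposition \ref{prop:key} gives a matrix $V$ of degree $d$ with $\delta(E_iY)=[V,E_iY]$ for all $i$. Multiplying on the left by $E_j$ with $j\neq i$ shows that $E_jVE_i=0$, so $V=\mathrm{diag}(v_1,\dots,v_n)$. Summing over $i$ then gives
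\[
\delta(x_l)=v_jx_l-x_lv_l\qquad\text{for all }j,l .
\]
Hence all $v_j$ equal one element $v$, and $\delta=\ad_v$. Since $\delta(z)=0$, the element $v$ commutes with $z$. The centralizer of a free generator consists of the series in that generator, so the coefficient of $\lambda$ in $v$ is $\beta z^{d-1}$ with $\beta\in\kk$. The coefficient of $\lambda$ in $\delta(x_l)=[v,x_l]$ now says that $\partial_l\Delta H+\beta z^{d-1}$ commutes with $x_l$. It therefore equals $\beta_lx_l^{d-1}$ with $\beta_l\in\kk$. By \eqref{eq:h},
\[
d\cdot\Delta H=\sum_l|x_l\,\partial_l\Delta H|=\sum_l\beta_l|x_l^d|-\beta|z^d| ,
\]
and $u\in\krv_n$ by Lemma \ref{lem:local}.
\end{proof}

\begin{Thm}\label{thm:group}
Let $g\in\Aut_+(L_n)$. There is a matrix $G\in\GL_n(R)$ with
\begin{equation}\label{eq:grp}
c\circ g=\Ad_G\circ\, g\circ c
\end{equation}
if and only if $g=\Ad_{e^b}\circ\, g'$ with $b\in L_n$ and $g'\in\KRV_n$.
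\end{Thm}
\begin{proof}
The $g$ satisfying \eqref{eq:grp} form a group $\mathcal K$: if $g$ and $g'$ have matrices $G$ and $G'$, then $gg'$ has the matrix $G\,g(G')$. The group contains $\Ad_{e^b}$, with the matrix $c(e^b)e^{-b}$.

Let $u\in\krv_n$. Applying Proposition \ref{prop:der} in each degree gives \eqref{eq:inf} for some $U$ without constant term. Hence $c\circ e^u=e^{u+\ad_U}\circ c$. The operator $S(a)=u(a)+Ua$ on $\Mat_n(R)$ satisfies
\[
S(ab)=S(a)b+a\,u(b)=(u+\ad_U)(a)\,b+a\,S(b).
\]
With $G=e^S(1)$ this gives $G\,e^u(a)=e^S(a)=e^{u+\ad_U}(a)\,G$. So $e^u\in\mathcal K$.

Conversely, let $g\in\mathcal K$, and write $g(x_i)=x_i+u(x_i)+\cdots$, where $u$ is homogeneous of degree $d\geq1$ and the dots have higher degree. We have
\begin{equation}\label{eq:G}
c(gx_i)\,G=G\,g(cx_i).
\end{equation}
If an invertible matrix $Z$ commutes with all $c(x_i)$, then $G$ may be replaced by $G\,g(Z)^{-1}$. By the degree one part of \eqref{eq:G} we may take for $Z$ the constant term of $G$, so we can assume that this term is $1$. If $G=1+G_m+\cdots$ with $G_m$ of degree $m<d$, then the degree $m+1$ part of \eqref{eq:G} allows us to take $Z=1+G_m$. So we can assume $G=1+U+\cdots$ with $U$ of degree $d$. The degree $d+1$ part of \eqref{eq:G} is then \eqref{eq:inf}.

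By Proposition \ref{prop:der} we have $u=\ad_b+u'$ with $u'\in\krv_n$, where $b$ and $u'$ have degree $d$. The element $(\Ad_{e^b}\circ\,e^{u'})^{-1}g$ lies in $\mathcal K$ and agrees with the identity to a higher order than $g$. Iterating, we write $g$ as a convergent product of inner automorphisms and elements of $\KRV_n$. The inner automorphisms form a normal subgroup, so they can be collected on the left.
\end{proof}

\section{Formal Riemann--Hilbert maps}

Let $P_{n+1}$ be the pure braid group with one moving strand followed by the strands $1,\dots,n$. Let $\F\subset P_{n+1}$ be the kernel of deleting the moving strand. It is the fundamental group of the plane with $n$ punctures, with standard free generators $\gamma_1,\dots,\gamma_n$.

Every $F\in\Aut_+(L_n)$ defines a homomorphism
\[
\theta_F\colon\F\longrightarrow\exp L_n,\qquad\gamma_i\longmapsto F(e^{x_i}).
\]
Pulling back along $\theta_F$ turns $L_n$-modules, that is Fuchsian systems, into local systems. Since the $\theta_F(\gamma_i)$ are group-like, this respects tensor products. The universal Fuchsian system is $R$, with $L_n$ acting on the left and the coefficients acting on the right. We write $R_F$ for the resulting $\F$--$R$-bimodule.

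\subsection{Multiplicative convolution}

Consider $P_{n+2}$ with strands $t,s,1,\dots,n$. Let $\Gamma$ be the kernel of deleting both $s$ and $t$. There are homomorphisms
\[
p,q\colon\Gamma\longrightarrow\F,\qquad\ell\colon\Gamma\longrightarrow\mathbb Z .
\]
Here $p$ deletes $t$, $q$ deletes $s$, and $\ell$ is the linking number of $s$ and $t$. The map $q$ is surjective. Its kernel $\Gamma_0$ is free of rank $n+1$, being the fundamental group of the plane in which $s$ moves, punctured at $t$ as well.

\begin{Def}
Let $M$ be an $\F$--$R$-bimodule, and let $\gamma\in\Gamma$ act on it by $e^{\lambda\ell(\gamma)}p(\gamma)$. The \emph{multiplicative convolution} of $M$ is
\[
C(M)=H_1(\Gamma_0;M),
\]
with its natural actions of $\Gamma/\Gamma_0=\F$ and of $R$. We say that $F$ \emph{commutes with convolution} if $C(R_F)$ is isomorphic, as an $\F$--$R$-bimodule, to $R^n$ with $\gamma\in\F$ acting by the matrix $c(\theta_F(\gamma))$.
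\end{Def}

Thus $C(M)$ is the local system of twisted cycles for the Euler integral with kernel $(s-t)^\lambda$. This is the construction of Katz \cite{Katz} and of Long and Moody \cite{Long}. Explicit matrices for it are given in \cite{DR1}, but we do not need them. The definition compares, on the universal system, the two orders in which one can convolve and pass to monodromy.

We use the following known facts. A Drinfeld associator exists over $\kk$. Together with a parenthesization of $m$ strands it defines a homomorphism $P_m\to\exp\mathfrak t_m$ to the group of the completed Drinfeld--Kohno Lie algebra. It sends each standard generator to $\exp(t_{ij}+\cdots)$, and these homomorphisms commute with the deletion of strands \cite{Dr,BN}. Fix a parenthesization $O$ of $1,\dots,n$. For the parenthesization $\bullet(O)$, the restriction to $\F$ is $\theta_{F_0}$, where $F_0$ is a solution of the KV problem \cite{AET}.

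\begin{Lem}\label{lem:base}
The automorphism $F_0$ commutes with convolution.
\end{Lem}
\begin{proof}
Let $\Psi\colon P_{n+2}\to\exp\mathfrak t_{n+2}$ be the homomorphism for $t(s(O))$. Write $a_i=t_{si}$, $b_i=t_{ti}$ and $\tau=t_{st}$. Then $\Psi$ maps $\Gamma$ to $\exp\mathfrak p$, where $\mathfrak p$ is generated by these elements. It maps $\Gamma_0$ to $\exp\mathfrak n$, where the ideal $\mathfrak n\subset\mathfrak p$ is freely generated by $a_1,\dots,a_n,\tau$. The braid relations give
\begin{equation}\label{eq:braid}
[b_i,a_j]=\delta_{ij}[a_i,\tau],\qquad[b_i,\tau]=[\tau,a_i].
\end{equation}
Deleting $s$ or $t$ turns $\Psi$ into $\theta_{F_0}$. Hence $\Gamma$ acts on $R_{F_0}$ through $\Psi$ and the $\mathfrak p$-action
\[
a_i\mapsto x_i,\qquad b_i\mapsto0,\qquad\tau\mapsto\lambda .
\]

Let $I$ and $J$ be the augmentation ideals of $\kk\Gamma_0$ and of the completed enveloping algebra $U\mathfrak n$. Both are free right modules of rank $n+1$. The map $\Psi$ sends the standard basis of $I$ to a basis of $J$, because it does so modulo $J^2$. So it induces a $\Gamma$-equivariant isomorphism
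\[
C(R_{F_0})=\ker\big(I\otimes_{\kk\Gamma_0}R\to R\big)\cong\ker\big(J\otimes_{U\mathfrak n}R\to R\big).
\]
The last map sends $\sum a_i\otimes r_i+\tau\otimes r_0$ to $\sum x_ir_i+\lambda r_0$. If this vanishes, then $r_1,\dots,r_n$ are divisible by $\lambda$. Hence the kernel is a free right $R$-module with basis
\[
v_j=a_j\otimes\lambda-\tau\otimes x_j,\qquad j=1,\dots,n.
\]
The ideal $\mathfrak n$ acts trivially on the kernel. By \eqref{eq:braid} we have $b_i(a_j\otimes r)=\delta_{ij}v_ir$ and $b_i(\tau\otimes r)=-v_ir$. Therefore
\[
b_iv_j=v_i\,(x_j+\delta_{ij}\lambda).
\]
So $b_i$ acts by the matrix $E_iY=c(x_i)$, and $\gamma\in\Gamma$ acts by $c(\theta_{F_0}(q\gamma))$.
\end{proof}

\begin{Thm}\label{thm:main}
An element $F\in\Aut_+(L_n)$ commutes with convolution if and only if $F=\Ad_{e^b}\circ\,F'$, where $b\in L_n$ and $F'$ is a solution of the KV problem.
\end{Thm}
\begin{proof}
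Write $F=gF_0$ with $g\in\Aut_+(L_n)$, so that $\theta_F=g\circ\theta_{F_0}$. The map $g\colon R_{F_0}\to R_F$ is an isomorphism of $\F$-modules. It fixes $\lambda$ and is $g$-semilinear for the right action of $R$. By Lemma \ref{lem:base}, the module $C(R_F)$ thus has a basis in which $\gamma$ acts by $g\big(c(\theta_{F_0}\gamma)\big)$. So $F$ commutes with convolution if and only if there is a $G\in\GL_n(R)$ with
\[
c\big(g(\theta_{F_0}\gamma)\big)=G\;g\big(c(\theta_{F_0}\gamma)\big)\,G^{-1}\qquad\text{for all }\gamma\in\F .
\]
The elements $\theta_{F_0}(\gamma)$ span a dense subspace of $A$, so this is \eqref{eq:grp}. By Theorem \ref{thm:group} it holds exactly when $g=\Ad_{e^b}\circ\,g'$ with $g'\in\KRV_n$. The solutions of the KV problem are exactly the $g'F_0$.
\end{proof}

\begin{Rem}
Inner automorphisms act trivially on moduli spaces. So by \cite{N}, a formal Riemann--Hilbert map that commutes with convolution is automatically Poisson. By \cite{AKKN1} it also linearizes the Turaev cobracket. In these terms, the conjecture of Alekseev and Torossian says that on the thrice punctured sphere, tensor product and convolution already force the pentagon equation.
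\end{Rem}

\subsection{Application to the moduli space of curves}

Let $n=N+1$ with $N\geq1$, and write $y=x_n$. Twisting by a system of rank one shifts $y$ by a scalar. Its generator is the derivation $\partial$ with $\partial y=1$ and $\partial x_i=0$ for $i\leq N$. A Hamiltonian $H$ of the Lie world of degree $m\geq3$ is invariant under twisting. Indeed, $\partial$ kills the Lie elements $a_i$ of \eqref{eq:div}, so $m\,\partial H=|a_n|$, and $a_n$ is a sum of commutators.

\begin{Prop}\label{prop:fin}
Let $H\in|A|$ be non-zero, linear in each of $x_1,\dots,x_N$, and of degree $d\geq1$ in $y$. If $\partial H=\Delta H=0$, then $d\leq\binom N2$.
\end{Prop}
\begin{proof}
Both operators preserve the cyclic order of $x_1,\dots,x_N$, so we may fix it. Encode the word $|x_1y^{m_1}\cdots x_Ny^{m_N}|$ by the monomial $y_1^{m_1}\cdots y_N^{m_N}$. Then $H$ becomes a polynomial $P$ of degree $d$. Let $S_i$ lower the exponent of $y_i$ by one and kill the monomials not divisible by $y_i$. Put $\pi_k=\sum_iS_i^k$.

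A run $y^m$ with $m\geq1$ contains $m-1$ repeated letters. Hence
\[
\partial=\sum_i\frac{\partial}{\partial y_i},\qquad\Delta=\partial-\pi_1 .
\]
On monomials one checks $[\partial,\pi_k]=-k\,\pi_{k+1}$. It follows that $\pi_kP=0$ for all $k\geq1$.

Pair $\kk[y_1,\dots,y_N]$ with itself so that the monomials are orthonormal. Then $\pi_k$ is the transpose of multiplication by the $k$-th power sum. So $P$ defines a non-zero functional on the degree $d$ part of the coinvariant algebra of the symmetric group on $N$ letters. This algebra vanishes in degrees above $\binom N2$.
\end{proof}

\begin{Rem}[Ass]
In the associative world the bound is attained, by the Vandermonde determinant.
\end{Rem}

\begin{Rem}
By polarization, Proposition \ref{prop:fin} shows that the linearized KV Lie algebra of \cite{NW} vanishes in weight $w$ and depth $D\geq2$ whenever $D\geq\binom{w-D}{2}$. The same then holds for its subalgebra defined by the linearized double shuffle equations. The Broadhurst--Kreimer conjecture predicts a much larger range.
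\end{Rem}

From now on $\kk=\mathbb Q$. Let $G_{g,n}$ be the complex spanned by connected graphs with first Betti number $g$ and $n$ labelled legs, without tadpoles and with all vertices of valence at least $3$. The edges are odd and the differential splits vertices. A graph with $k$ inner edges is given the degree $k-2g-n+3$. We use the following results.

\begin{itemize}
\item[(a)] For $g,n\geq1$ we have $H^j(G_{g,n})\cong W_0H_c^{j+2g+n-3}(\M_{g,n};\mathbb Q)$ \cite{CGP}. By Poincar\'e duality and Harer's theorem \cite{Har}, this vanishes for $j\leq0$. For $j=1$ it is dual to the group in Theorem B.
\item[(b)] The cohomology of $G_{0,n}$ is concentrated in degree $0$, where it consists of trivalent trees modulo the Jacobi identity.
\item[(c)] Filter the complex of internally connected graphs by the number of internal loops. On the first page, the trees form the special derivations, and the trivalent one-loop graphs map to $|A|$. Under this map the first differential on trees becomes the divergence \cite{SW}.
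\end{itemize}

For $N\geq0$ and $g\geq0$, let $\widehat K_{N,g}$ be defined like $G_{g,N}$, except that the graphs have one distinguished vertex $y$, of any valence $\geq1$. When $y$ is split, a new ordinary vertex joined to $y$ takes over at least two of its edges. Let $K_{N,g}\subset\widehat K_{N,g}$ be the subcomplex of graphs that stay connected when $y$ is removed. In the language of \cite{SW}, it consists of the internally connected graphs with $N+1$ external vertices, the first $N$ of which are univalent.

\begin{Lem}\label{lem:acyclic}
The complex $K_{N,g}$ is acyclic for $g\geq1$.
\end{Lem}
\begin{proof}
We first treat $\widehat K_{N,g}$, by the argument of Lambrechts and Voli\'c \cite{LV}. The graphs in which $y$ is univalent span a subcomplex. Since $g\geq1$, the edge at $y$ in such a graph ends at an ordinary vertex. Consider the component of the differential that maps the other graphs to this subcomplex. It moves all edges at $y$ to the new vertex, and it is an isomorphism. So $\widehat K_{N,g}$ is acyclic.

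Now use induction on $N+g$. Filter $\widehat K_{N,g}$ by the number of components left when $y$ is removed. The first step of the filtration is $K_{N,g}$. Each of the other graded pieces is a direct summand of a sum of tensor products
\[
K_{N_1,g_1}\otimes\dots\otimes K_{N_r,g_r},\qquad r\geq2,\quad\sum N_i=N,\quad\sum g_i=g .
\]
Since $K_{0,0}=0$, in a non-zero product every $N_i+g_i$ is smaller than $N+g$. Some $g_i$ is positive, so the product is acyclic by induction. Hence the inclusion $K_{N,g}\subset\widehat K_{N,g}$ is a quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $N=n-1$. Filter $K_{N,g}$ by the first Betti number $r$ of the graph with $y$ removed. Then $0\leq r\leq g$, and $y$ has valence $m=g-r+1$. The $r$-th graded piece is the space of coinvariants of $G_{r,N+m}$, twisted by a sign, under permutations of $m$ legs. We grade $K_{N,g}$ by the degrees of these pieces, so that its differential has degree one. The piece $r=g$ is the subcomplex $G_{g,n}$.

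By Lemma \ref{lem:acyclic} the spectral sequence converges to zero. The classes in $H^1(G_{g,n})$ come from a subcomplex, so each of them must be hit by a differential starting in degree $0$. By (a), the first page in degree $0$ has only the term $r=0$. Hence the $g$-th differential maps a subspace of this term onto $H^1(G_{g,n})$. Since $g\geq2$, that subspace lies in the kernel of the first differential.

By (b) and (c), this kernel consists of Hamiltonians $H$ of the Lie world with $\Delta H=0$ that are linear in $x_1,\dots,x_N$ and have degree $g+1$ in $y$. They also satisfy $\partial H=0$. Since $g+1>\binom N2$, Proposition \ref{prop:fin} gives $H=0$. So $H^1(G_{g,n})=0$, and the theorem follows from (a).
\end{proof}

\begin{thebibliography}{AKKN2}

\bibitem[AET]{AET} A.~Alekseev, B.~Enriquez, C.~Torossian, \emph{Drinfeld associators, braid groups and explicit solutions of the Kashiwara--Vergne equations}, Publ. Math. IH\'ES 112 (2010), 143--189.

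\bibitem[AKKN1]{AKKN1} A.~Alekseev, N.~Kawazumi, Y.~Kuno, F.~Naef, \emph{The Goldman--Turaev Lie bialgebra in genus zero and the Kashiwara--Vergne problem}, Adv. Math. 326 (2018), 1--53.

\bibitem[AKKN2]{AKKN2} A.~Alekseev, N.~Kawazumi, Y.~Kuno, F.~Naef, \emph{Goldman--Turaev formality implies Kashiwara--Vergne}, Quantum Topol. 11 (2020), 657--689.

\bibitem[AT]{AT} A.~Alekseev, C.~Torossian, \emph{The Kashiwara--Vergne conjecture and Drinfeld's associators}, Ann. of Math. 175 (2012), 415--463.

\bibitem[BN]{BN} D.~Bar-Natan, \emph{On associators and the Grothendieck--Teichm\"uller group I}, Selecta Math. 4 (1998), 183--212.

\bibitem[BND]{BND} D.~Bar-Natan, Z.~Dancso, \emph{Finite type invariants of w-knotted objects II: tangles, foams and the Kashiwara--Vergne problem}, Math. Ann. 367 (2017), 1517--1586.

\bibitem[Ch]{Ch} M.~Chan, \emph{Topology of the tropical moduli spaces $\Delta_{2,n}$}, Beitr. Algebra Geom. 63 (2022), 69--93.

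\bibitem[CGP]{CGP} M.~Chan, S.~Galatius, S.~Payne, \emph{Topology of moduli spaces of tropical curves with marked points}, in: Facets of Algebraic Geometry I, Cambridge Univ. Press, 2022, 77--131.

\bibitem[CFP]{CFP} T.~Church, B.~Farb, A.~Putman, \emph{The rational cohomology of the mapping class group vanishes in its virtual cohomological dimension}, Int. Math. Res. Not. 2012, 5025--5030.

\bibitem[DR1]{DR1} M.~Dettweiler, S.~Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. 30 (2000), 761--798.

\bibitem[DR2]{DR2} M.~Dettweiler, S.~Reiter, \emph{Middle convolution of Fuchsian systems and the construction of rigid differential systems}, J. Algebra 318 (2007), 1--24.

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$}, Leningrad Math. J. 2 (1991), 829--860.

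\bibitem[EF]{EF} B.~Enriquez, H.~Furusho, \emph{Double shuffle Lie algebra and special derivations}, arXiv:2505.02265.

\bibitem[HF]{HF} Y.~Haraoka, G.~Filipuk, \emph{Middle convolution and deformation for Fuchsian systems}, J. London Math. Soc. 76 (2007), 438--450.

\bibitem[Har]{Har} J.~Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. 84 (1986), 157--176.

\bibitem[Hd]{Hd} J.~Harnad, \emph{Dual isomonodromic deformations and moment maps to loop algebras}, Comm. Math. Phys. 166 (1994), 337--365.

\bibitem[Jef]{Jef} L.~Jeffrey, \emph{Extended moduli spaces of flat connections on Riemann surfaces}, Math. Ann. 298 (1994), 667--692.

\bibitem[Ka]{Katz} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton Univ. Press, 1996.

\bibitem[Ko]{K} M.~Kontsevich, \emph{Formal (non)-commutative symplectic geometry}, in: The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993, 173--187.

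\bibitem[Ku]{Ku} Y.~Kuno, \emph{Emergent version of Drinfeld's associator equations}, arXiv:2504.02549.

\bibitem[LV]{LV} P.~Lambrechts, I.~Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. 230 (2014).

\bibitem[Lo]{Long} D.~Long, \emph{Constructing representations of braid groups}, Comm. Anal. Geom. 2 (1994), 217--238.

\bibitem[MSS]{MSS} S.~Morita, T.~Sakasai, M.~Suzuki, \emph{Abelianizations of derivation Lie algebras of the free associative algebra and the free Lie algebra}, Duke Math. J. 162 (2013), 965--1002.

\bibitem[N]{N} F.~Naef, \emph{Poisson brackets in Kontsevich's ``Lie World''}, arXiv preprint, August 2016.

\bibitem[NW]{NW} F.~Naef, T.~Willwacher, \emph{Numerical computation of linearized KV and the Deligne--Drinfeld and Broadhurst--Kreimer conjectures}, arXiv:2508.08081.

\bibitem[O]{OAI} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint, September 2026.

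\bibitem[Sch]{Sch} L.~Schneps, \emph{Double shuffle and Kashiwara--Vergne Lie algebras}, J. Algebra 367 (2012), 54--74.

\bibitem[SW]{SW} P.~\v Severa, T.~Willwacher, \emph{Equivalence of formalities of the little discs operad}, Duke Math. J. 160 (2011), 175--206.

\bibitem[W]{W} T.~Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.

\end{thebibliography}

\end{document}
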